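\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}

\title{On the Exponent of Shallow-Cell Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ ranges over a set $X$, a \emph{cell} is the collection of ranges
that contain some point of $X$. It is \emph{shallow} if its size is bounded
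by a constant. The complexity of a union, of a lower envelope, or of a convex
hull is essentially a count of shallow cells. Which growth rates can such a
count have?

We determine the possible exponents for all families of ranges defined by a
fixed formula in strict inequalities whose coefficients vary freely. The set
$X$, and the functions that the coefficients multiply, are arbitrary. We prove
that the worst-case number of shallow cells is $n^{r+o(1)}$ for an
\emph{integer} $r$, and that $r$ is the largest dimension in which the family
contains arbitrarily large grids. Thus a product construction is always nearly
optimal. In particular, every family of halfspaces in $\R^d$ satisfies its own
Upper Bound Theorem, with an integer exponent.

Neither the $o(1)$ term nor the freedom of the coefficients can be dispensed
with. For semialgebraic families, we also show how to bound $r$ by slicing the
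domain.
\end{abstract}

\section{Introduction}

\paragraph{Problem statement.}
Let $X$ be a nonempty set, and let $\F$ be a family of subsets of $X$, called
\emph{ranges}. For a finite $P\subseteq\F$ and a point $x\in X$, the set
\[
   P_x=\{\gamma\in P \mid x\in\gamma\}
\]
is a \emph{cell} of $P$, and its size is its \emph{depth}. Let $\varphi_k(n)$
be the maximum number of distinct cells of depth at most $k$, over all
$P\subseteq\F$ with $|P|\le n$. We are interested in the growth of
$\varphi_k(n)$ when $k$ is a large constant.

We consider the following families. Let $V_1,\dots,V_s$ be finite-dimensional
affine spaces of real functions on $X$, and let $\Phi$ be a formula in $s$
variables, built with \textsc{and} and \textsc{or}. The ranges
\[
   \bigl\{x\in X \bigm| \Phi\bigl(f_1(x)<0,\dots,f_s(x)<0\bigr)\bigr\},
   \qquad f_1\in V_1,\ \dots,\ f_s\in V_s,
\]
form a \emph{linear family}. The linearity is in the coefficients only, and
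nothing is assumed about the dependence on $x$. Examples are open halfspaces,
balls, boxes, regions above segments, and regions above graphs of polynomials
of bounded degree. Their restrictions to any subset of the space are linear
families as well.

\paragraph{Background.}
In the usual geometric settings, random sampling \cite{CS89} shows that
counting shallow cells is the same problem as bounding the complexity of the
union of the ranges. The count also governs the size of $\eps$-nets and the
approximability of geometric set cover \cite{CGKS12}. It has been studied one
family at a time. The exponent is $\floor{d/2}$ for halfspaces in $\R^d$, by
the Upper Bound Theorem \cite{McM70}. It is $m$ for regions above $m$-variate
polynomials, by Sharir's bound on lower envelopes \cite{Sha94}. These proofs
have little in common, yet both answers are integers, and both are attained by
products. Elsewhere in combinatorial geometry fractional exponents are common,
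as in the Szemer\'edi--Trotter theorem \cite{ST83}. They also occur when one
counts all the cells of a semialgebraic family \cite{ADHMS16}.

This raises the question of whether the integers are a coincidence. We have
not seen it posed in this generality, but it is present whenever the known
upper and lower bounds for a union or an envelope differ by a power of $n$.

The closest earlier results concern restricted structures. Marcus and Tardos
\cite{MT04} showed that an $n\times n$ zero-one matrix with no large grid
minor has $O(n)$ ones, and Klazar and Marcus \cite{KM07} obtained
$O(n^{r-1})$ for $r$-dimensional matrices. Fox and Pach \cite{FP10} proved a
linear bound for string graphs with no large biclique. Basit et al.\
\cite{BCSTT21} proved a bound of $O(n^{r-1+\eps})$ for semilinear $r$-partite
hypergraphs with no large complete $r$-partite subhypergraph. Basit and Tran
\cite{BT25} showed that the shatter function of a semilinear set system grows
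with an integer exponent. In the last two papers the inequalities are linear
in the point and the parameters jointly, which excludes even halfplanes of
varying slope.

\paragraph{Our results.}
Write $[K]=\{1,\dots,K\}$. An \emph{$r$-grid of side $K$} consists of ranges
$u_{i,l}\in\F$, for $i\in[r]$ and $l\in[K]$, and points $x_a\in X$, for
$a\in[K]^r$, such that
\[
    x_a\in u_{i,l}\iff l=a_i .
\]
The ranges $u_{i,1},\dots,u_{i,K}$ form its $i$th \emph{row}. (In model theory
such arrays are called ict-patterns; see \cite{KOU13}.) The \emph{grid
dimension} of $\F$ is the largest $r$ for which there are $r$-grids of every
side. A grid has $rK$ ranges and $K^r$ cells of depth $r$, so it gives the
obvious lower bound. We show that one cannot do much better.
Table~\ref{tbl} lists the bounds.

\begin{itemize}
\item For every linear family of grid dimension $r$, and every $k\ge r$, we
prove that $\varphi_k(n)=n^{r+o(1)}$. Consequently, for an integer $q$, a
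bound of $o(n^q)$ on $\varphi_q$ improves automatically to $O(n^{q-1+\eps})$
on every $\varphi_k$. For example, the growth is either nearly linear, at
most, or else at least quadratic.

\item Let $H$ be an arbitrary family of halfspaces in $\R^d$. The maximum
number of subsets of bounded size that $H$ cuts from $n$ points grows with an
integer exponent. The same holds for the lowest levels of $n$ functions taken
from any finite-dimensional space.

\item The theorem is sharp in two senses. The $o(1)$ is needed already for
segments in the plane, and there is a semialgebraic family that is not linear
and has exponent $4/3$.

\item Proving an upper bound now amounts to excluding a single finite
configuration, and for this Ramsey's theorem can be used at no cost. As an
illustration, we show that fixing one real parameter lowers the exponent of a
semialgebraic family by at most one. This interpolates between the two
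classical bounds quoted above.
\end{itemize}

\begin{table}[t]
\centering\small
\begin{tabular}{|l|c|c|}
\hline
Ranges & Shallow cells & Ref.\\
\hline\hline
linear, no $r$-grid of side $K$ & $O(n^{r-1+\eps})$ & Theorem~\ref{thm:grid}\\
\hline
linear, grid dimension $r$ & $\Omega(n^r)$ and $O(n^{r+\eps})$
   & Theorem~\ref{thm:main}\\
\hline
the same, for non-constant depth $k$ & $O\bigl((n/k)^{r+\eps}k^{O(1)}\bigr)$
   & Corollary~\ref{cor:depth}\\
\hline\hline
semialgebraic, not linear & can be $\Theta(n^{4/3})$ & Remark~\ref{rem:43}\\
\hline
polynomial in $m$ variables, affine in $d$ more
   & $n^{m+\floor{d/2}+o(1)}$ & Corollary~\ref{cor:mixed}\\
\hline
\end{tabular}
\caption{Bounds for $n$ ranges. Here $\eps>0$ is an arbitrary constant.}
\label{tbl}
\end{table}

\paragraph{Our techniques.}
If there are many more than $n^{r-1}$ shallow cells, then they contain a set
of $r$-tuples of ranges in which every entry can be replaced in polynomially
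many ways. This set can be very sparse, and it need not contain a product,
even of side two. So we build the grid from other ranges, obtained by rounding
the given ones to a collection of constant size. The rounding is the halfspace
container lemma of Braverman et al.\ \cite{BKMS19}, a relative of cuttings
\cite{Cla87}. It is the only step of the construction that uses linearity.

We trade the coordinates of the tuples for rows of the grid, one at a time.
First we pass to a densest subset of the tuples. As in the work of Koml\'os
and Szemer\'edi on graphs \cite{KS94}, it is an expander: if we start in a
small subset and change an entry, we usually leave the subset. Each rounded
range defines such a small subset. If no new row can be formed, then one of
these subsets fails to expand. The main difficulty is that the new row has to
serve many points of the existing partial grid simultaneously. We handle this
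with a sequence of thresholds whose length does not depend on the size of that
grid.

\section{Rounding ranges}

\begin{definition}
Let $b$ be a positive integer. A family $\F$ is \emph{$b$-roundable} if the
following holds for every finite $P\subseteq\F$, every finite multiset $Y$ of
points of $X$, and every $\beta\in(0,1/2]$. There is a set $U\subseteq\F$ with
$|U|\le\beta^{-b}$, such that every $\gamma\in P$ is covered by at most $b$
ranges of $U$, each containing at most $\beta|Y|$ points of $Y$ outside
$\gamma$.
\end{definition}

For a single inequality, the next lemma is essentially the container lemma of
\cite{BKMS19}. We repeat the short argument, since we need the covering sets
to belong to $\F$.

\begin{lemma}\label{lem:round}
A linear family defined by $s$ spaces, each of dimension at most $D$, is
$b$-roundable for some $b$ that depends only on $s$ and $D$.
\end{lemma}

\begin{proof}
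First let $s=1$ and $\dim V_1=D$. Choose a defining function for each range of
$P$, and a $D$-simplex $\sigma\subseteq V_1$ containing all these functions.
The sets $\{y \mid u(y)<0\le f(y)\}$, for $u,f\in V_1$, have VC dimension
bounded in terms of $D$. By the $\eps$-net theorem \cite{HW87}, there is a set
$N\subseteq Y$ of size $O(\beta^{-1}\log\beta^{-1})$ that meets every such set
containing more than $\beta|Y|$ points of $Y$. For $f\in\sigma$, let
\[
   Q_f=\{u\in\sigma \mid u(y)\ge0 \text{ for all $y\in N$ with $f(y)\ge 0$}\}.
\]
This is a polytope containing $f$, so $f$ is a convex combination of at most
$D+1$ of its vertices. Wherever $f$ is negative, one of these vertices is
negative. For each vertex $u$, the set $\{y\mid u(y)<0\le f(y)\}$ avoids $N$,
and so it contains at most $\beta|Y|$ points of $Y$. All the polytopes $Q_f$
are defined by the same $|N|+D+1$ hyperplanes. Hence they have
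$O(\beta^{-D-1})$ distinct vertices in total.

For general $s$, do this in each space with $\beta/s$ in place of $\beta$. Let
$U$ consist of the ranges defined by one vertex from each space. Suppose
$\gamma$ is defined by $f_1,\dots,f_s$, and consider the at most $(D+1)^s$
ranges obtained by replacing each $f_i$ with one of its chosen vertices $u_i$.
They cover $\gamma$, since $\Phi$ is monotone. For the same reason, a point
$y$ that lies in one of them but not in $\gamma$ satisfies
$u_i(y)<0\le f_i(y)$ for some $i$. There are at most $\beta|Y|$ such points in
$Y$. Finally, $|U|=O(\beta^{-s(D+1)})$, which is at most $\beta^{-b}$ for
large $b$.
\end{proof}

\section{Sets of tuples}

In this section $P$ is any set of $n$ elements.

\begin{definition}[Fibers]
Let $E\subseteq P^q$. The \emph{fiber} of $e\in E$ in \emph{direction}
$i\in[q]$ is the set of tuples of $E$ that agree with $e$ outside the $i$th
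coordinate. Let $\fib(E)$ be the number of fibers, summed over the $q$
directions. The set $E$ is \emph{$\Delta$-thick} if it is nonempty and all its
fibers have size at least $\Delta$. (For $q=0$, the set consisting of the
empty tuple has no fibers, and it is $\Delta$-thick for all $\Delta$.)
\end{definition}

\begin{lemma}\label{lem:start}
Let $\Delta\ge1$ and $1\le r\le k$. Consider a collection of more than
$n^{r-1}(2\Delta)^k$ subsets of $P$, each of size between $r$ and $k$. Then
there is a $\Delta$-thick set $E\subseteq P^r$ such that the entries of each
tuple of $E$ lie in a common member of the collection.
\end{lemma}

\begin{proof}
Suppose that an $(r-1)$-set $G$ is contained in some member, and that the
members containing $G$ cover fewer than $\Delta$ elements outside $G$. Delete
all these members. There are at most $(\Delta+1)^k\le(2\Delta)^k$ of them.
Repeat as long as possible. Each $G$ is used at most once, so some members
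survive. Let $E$ consist of all $r$-tuples of distinct elements that lie in a
common surviving member.
\end{proof}

\begin{lemma}\label{lem:thick}
Let $q\ge1$, and let $E\subseteq P^q$ be nonempty.

\noindent
(I) The set $E$ has a $\Delta$-thick subset, for $\Delta=|E|/\fib(E)$.

\noindent
(II) If $E$ is $\Delta$-thick, then so is its projection to $P^{q-1}$ along
any coordinate.
\end{lemma}

\begin{proof}
For (I), repeatedly delete a fiber that has fewer than $\Delta$ remaining
tuples. Each fiber is deleted at most once, so fewer than $\Delta\fib(E)=|E|$
tuples are lost. For (II), a fiber of $E$ in any other direction projects
injectively into a fiber of the projection, and every fiber of the projection
receives one.
\end{proof}

\begin{definition}[Expansion]
Let $q\ge 1$ and $0<\theta<1$. A nonempty set $E\subseteq P^q$, with
$\Delta=|E|/\fib(E)$, is \emph{$\theta$-expanding} if every nonempty
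$F\subseteq E$ satisfies
\begin{equation}\label{eq:expand}
   \fib(F)\ \ge\ \frac{|F|}{\Delta}\Bigl(\frac{|E|}{|F|}\Bigr)^{\theta}.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:expand}
Let $q\ge1$, $0<\eta\le1$, and $\theta=\eta/(2q)$. Every $n^\eta$-thick set
$E^*\subseteq P^q$ has a $\theta$-expanding subset $E$ with
$|E|/\fib(E)\ge n^{\eta/2}/q$.
\end{lemma}

\begin{proof}
Choose a nonempty $E\subseteq E^*$ that maximizes $|E|^{1-\theta}/\fib(E)$.
Comparing $E$ with a subset $F$ gives \eqref{eq:expand}. Since
$\fib(E^*)\le q|E^*|/n^\eta$ and $|E^*|\le n^q$, comparing $E$ with $E^*$
gives
\[
   \frac{|E|}{\fib(E)}\ \ge\ \frac{|E|^{1-\theta}}{\fib(E)}
   \ \ge\ \frac{|E^*|^{1-\theta}}{\fib(E^*)}
   \ \ge\ \frac{n^{\eta-q\theta}}{q}. \qedhere
\]
\end{proof}

\section{Finding a grid}

\subsection{Splitting fibers}

Let $\F$ be $b$-roundable, let $P\subseteq\F$ be finite, and let
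$E\subseteq P^q$. Suppose we have a nonempty finite index set $A$, and a point
$x_{e,a}\in X$ for every $e\in E$ and $a\in A$. (Later, $A$ will index the
points of the grid built so far.) For a range $u$, let
\[
   S(e,u)=\{a\in A \mid x_{e,a}\in u\}.
\]
The \emph{weight} of $u$ is the fraction of the pairs $(e,a)$ for which
$x_{e,a}\in u$.

\begin{definition}
A fiber of $E$ is \emph{$(K,c)$-split} by a set $U\subseteq\F$ if there are
tuples $e_1,\dots,e_K$ in the fiber, ranges $u_1,\dots,u_K\in U$, and a set
$S\subseteq A$ with $|S|\ge c|A|$, such that
\[
   x_{e_l,a}\in u_{l'}\iff l=l'
   \qquad\text{for all $a\in S$ and $l,l'\in[K]$.}
\]
\end{definition}

The next lemma is the heart of the proof. It is essential that $c$ does not
depend on $|A|$.

\begin{lemma}\label{lem:split}
There are constants $c=c(b,K,\theta)>0$ and
$\beta=\beta(b,K,\theta,q,|A|)\in(0,1/2]$ with the following property. Suppose
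that $E$ is $\theta$-expanding, and that for at least $3|E|/4$ tuples $e$
there is a range $\gamma_e\in P$ of weight at most $\beta$ with
$S(e,\gamma_e)=A$. Then there is a set $U\subseteq\F$, with
$|U|\le\beta^{-b}$, such that at least $|E|/4$ tuples lie in a fiber that is
$(K,c)$-split by $U$.
\end{lemma}

\begin{proof}
Let $\Delta=|E|/\fib(E)$, and set
\[
   L=\ceil{2b/\theta},\qquad
   c=\frac{1}{b\,(2K^2)^{L}},\qquad
   \rho=\frac{1}{8LK\,2^{|A|}},\qquad
   s_j=(2K^2)^j\,c|A| \quad (0\le j\le L).
\]
Thus $s_0=c|A|$ and $s_L=|A|/b$. Choose $\beta$ so small that
\begin{equation}\label{eq:beta}
   \rho\,\bigl(c/(2\beta)\bigr)^{\theta}\ >\ 4q\,\beta^{-\theta/2}.
\end{equation}
Round $P$ with parameter $\beta$, with respect to the multiset of all the
points $x_{e,a}$. Let $U$ consist of the resulting ranges that have weight at
most $2\beta$. Each $\gamma_e$ is covered by at most $b$ ranges of $U$. Hence,
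whenever $\gamma_e$ exists, some $u\in U$ has $|S(e,u)|\ge s_L$.

Let $E_0$ be the set of tuples that lie in no split fiber, and assume for
contradiction that $|E_0|>3|E|/4$. We define sets
$E_0\supseteq E_1\supseteq\dots\supseteq E_L$. Given $E_j$, let
\[
   E_j(u)=\{e\in E_j \mid |S(e,u)|\ge s_j\}\qquad\text{for } u\in U.
\]
For $j<L$, a tuple $e\in E_j$ is \emph{exposed} in a fiber $\ell$ of $E$ that
contains it, if some $u\in U$ satisfies
\[
   |S(e,u)|\ge s_{j+1}\qquad\text{and}\qquad |\ell\cap E_j(u)|\le\rho\Delta .
\]
Let $E_{j+1}$ consist of the tuples of $E_j$ that are exposed in no fiber.

\medskip\noindent\emph{Few tuples are exposed.}
Fix $j<L$ and a fiber $\ell$. We claim that fewer than
$2^{|A|}\cdot2K\rho\Delta$ tuples of $E_j$ are exposed in $\ell$. Suppose not,
and choose for each exposed tuple $e$ a range $u_e$ that exposes it. There is
a set $W$ of at least $2K\rho\Delta$ exposed tuples for which $S(e,u_e)$ is
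the same set $S^*$. Draw an arc from $e\in W$ to every other tuple of
$W\cap E_j(u_e)$. Since $e$ itself lies in $E_j(u_e)$, its outdegree is at
most $\rho\Delta-1$. The underlying graph has average degree at most
$2\rho\Delta-2$, so by Tur\'an's theorem it has an independent set
$e_1,\dots,e_K$. Put $u_l=u_{e_l}$. Independence means that
$|S(e_l,u_{l'})|<s_j$ for all $l\ne l'$. Therefore
\[
   S=S^*\setminus\bigcup_{l\ne l'}S(e_l,u_{l'})
\]
has size at least $s_{j+1}-K^2s_j\ge c|A|$, and $\ell$ is split. This is
impossible, because $\ell$ contains a tuple of $E_0$. The claim follows.

Summing over the fibers, we get
$|E_j\setminus E_{j+1}|\le 2^{|A|+1}K\rho\Delta\fib(E)=|E|/(4L)$. Hence
$|E_L|>|E|/2$.

\medskip\noindent\emph{A small set that does not expand.}
At least $|E|/4$ tuples $e\in E_L$ have a range $\gamma_e$, and each of them
lies in $E_L(u)$ for some $u\in U$. So we can fix $u\in U$ with
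$|E_L(u)|\ge\beta^b|E|/4$. Consider the chain
\[
   E\supseteq E_0(u)\supseteq E_1(u)\supseteq\dots\supseteq E_L(u).
\]
For some $j<L$, the set $F=E_{j+1}(u)$ satisfies
\[
   |E_j(u)|\ \le\ (4\beta^{-b})^{1/L}\,|F|\ \le\ 4\beta^{-\theta/2}\,|F| .
\]
No tuple of $F$ was exposed in round $j$. Thus every fiber of $E$ that meets
$F$ contains more than $\rho\Delta$ tuples of $E_j(u)$. There are $\fib(F)$
such fibers, and a tuple lies in $q$ fibers, so
\[
   \rho\Delta\fib(F)\ \le\ q\,|E_j(u)|\ \le\ 4q\,\beta^{-\theta/2}\,|F|.
\]
On the other hand, $u$ has weight at most $2\beta$, and $|S(e,u)|\ge c|A|$ for
all $e\in F$. Hence $|F|\le2\beta|E|/c$, and \eqref{eq:expand} yields
$\Delta\fib(F)\ge\bigl(c/(2\beta)\bigr)^\theta|F|$. The two estimates
contradict \eqref{eq:beta}.
\end{proof}

\subsection{Adding a row}

Let $P\subseteq\F$ be a set of $n$ ranges, and fix a depth $k$.

\begin{definition}[Partial grids]
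A \emph{partial grid} with $j$ rows and side $M$, over a set
$E\subseteq P^q$, consists of ranges $u_{i,l}\in\F$, for $i\in[j]$ and
$l\in[M]$, and points $x_{e,a}\in X$, for $e\in E$ and $a\in[M]^j$, such that
\begin{itemize}
\item[(i)] $x_{e,a}\in u_{i,l}$ if and only if $l=a_i$,
\item[(ii)] $x_{e,a}$ lies in every entry of $e$, and
\item[(iii)] $x_{e,a}$ lies in at most $k$ ranges of $P$.
\end{itemize}
Note that the rows are the same for all $e$, and they need not come from $P$.
\end{definition}

\begin{fact}[Erd\H{o}s \cite{Erd64}]\label{fact:erdos}
For all $j$, $K$ and $c>0$, there is an $M$ such that every subset of $[M]^j$
of size at least $cM^j$ contains a box $B_1\times\dots\times B_j$ with
$|B_1|=\dots=|B_j|=K$.
\end{fact}

\begin{lemma}\label{lem:row}
For all $b,k,K,q\ge1$, $j\ge0$ and $\eta\in(0,1]$, there are $M$ and $n_0$
such that the following holds when $\F$ is $b$-roundable and $n\ge n_0$. If
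there is a partial grid with $j$ rows and side $M$ over an $n^\eta$-thick
subset of $P^q$, then there is a partial grid with $j+1$ rows and side $K$
over an $n^{\eta/3}$-thick subset of $P^{q-1}$.
\end{lemma}

\begin{proof}
Let $\theta=\eta/(2q)$. Take $c$ from Lemma~\ref{lem:split}, then $M$ from
Fact~\ref{fact:erdos}, and then $\beta$ from Lemma~\ref{lem:split} for
$A=[M]^j$. By Lemma~\ref{lem:expand}, we can restrict the partial grid to a
$\theta$-expanding set $E$ with $\Delta=|E|/\fib(E)\ge n^{\eta/2}/q$.

By (iii), the weights of the ranges of $P$ sum to at most $k$. So at most
$k/\beta$ of them have weight above $\beta$, and at most $(k/\beta)^q$ tuples
consist only of such ranges. This is less than $|E|/4$ for large $n$, since
$|E|\ge\Delta$. Every other tuple $e$ has an entry $\gamma_e$ of weight at
most $\beta$, and $S(e,\gamma_e)=A$ by (ii). Thus Lemma~\ref{lem:split}
applies.

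For each split fiber, fix tuples $e_1,\dots,e_K$, ranges $u_1,\dots,u_K$, and
a set $S$ that split it. Fix also a box $B=B_1\times\dots\times B_j\subseteq S$
of side $K$. Label the fiber with its direction, the sequence
$u_1,\dots,u_K$, and $B$. The number of labels is at most
$C=q\beta^{-bK}2^{|A|}$, which does not depend on $n$. For some label, the
union $F$ of the fibers that carry it has size at least $|E|/(4C)$. As
$\fib(F)\le\fib(E)$, Lemma~\ref{lem:thick} provides a $\Delta/(4C)$-thick
subset of $F$. Let $E'\subseteq P^{q-1}$ be its projection along the direction
of the label. By the same lemma, $E'$ is $n^{\eta/3}$-thick for large $n$.

In the $i$th old row keep the ranges indexed by $B_i$, and add
$u_1,\dots,u_K$ as a new row. Each $g\in E'$ is the projection of a fiber that
carries the chosen label. If $e_1,\dots,e_K$ are the tuples fixed for this
fiber, set
\[
   x_{g,(a,l)}=x_{e_l,a}\qquad\text{for $a\in B$ and $l\in[K]$},
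\]
and renumber each $B_i$ as $[K]$. Property (i) is inherited for the old rows,
and it holds for the new row because $B\subseteq S$. Property (ii) holds since
every entry of $g$ is an entry of $e_l$. Property (iii) is inherited.
\end{proof}

\subsection{The result}

\begin{theorem}\label{thm:grid}
Let $r\ge1$, and let $\F$ be a $b$-roundable family with no $r$-grid of side
$K$. Then $\varphi_k(n)=O(n^{r-1+\eps})$ for all $k$ and $\eps>0$, where the
constant depends only on $b$, $r$, $K$, $k$ and $\eps$.
\end{theorem}

\begin{proof}
There are $O(n^{r-1})$ cells of depth less than $r$, so assume that $k\ge r$,
and also that $\eps\le 1$. Let $\eta_j=\eps/(3^jk)$ and $M_r=K$. For
$j=r-1,\dots,0$, let $M_j$ be the side that Lemma~\ref{lem:row} requires, for
$q=r-j$ and $\eta=\eta_j$, in order to produce side $M_{j+1}$. We may assume
that $n$ exceeds all $r$ of the corresponding thresholds $n_0$.

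Suppose that a set $P$ of $n$ ranges has more than $2^kn^{r-1+\eps}$ cells of
depth between $r$ and $k$. Lemma~\ref{lem:start} gives an $n^{\eta_0}$-thick
set of $r$-tuples, each contained in one of these cells. Choosing for each
tuple a point that defines its cell, we get a partial grid with no rows. Now
apply Lemma~\ref{lem:row} $r$ times. The outcome is a partial grid with $r$
rows and side $K$ over the empty tuple. This is an $r$-grid of side $K$, a
contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
Every linear family has a finite grid dimension $r$. For all $k\ge r$ and
$\eps>0$, we have $\varphi_k(n)=\Omega(n^r)$ and $\varphi_k(n)=O(n^{r+\eps})$.
\end{theorem}

\begin{proof}
Suppose the family is defined by $s$ spaces of dimension at most $D$.
Evaluation at a point of $X$ is a linear functional on the span of $V_i$, so
$n$ functions of $V_i$ have $O(n^{D+1})$ sign patterns. Hence $n$ ranges have
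$O(n^{s(D+1)})$ cells in all, and $r$ is finite. An $r$-grid of side
$\floor{n/r}$ gives the lower bound, which is trivial for $r=0$. For some $K$
there is no $(r+1)$-grid of side $K$, so Lemma~\ref{lem:round} and
Theorem~\ref{thm:grid} give the upper bound.
\end{proof}

\begin{corollary}\label{cor:two}
In each of the following settings there is an integer $r$ such that, for every
constant $k\ge r$, the stated quantity is $n^{r+o(1)}$.

\smallskip\noindent
(I) Let $H$ be any nonempty family of open halfspaces in $\R^d$. Consider the
maximum, over sets $Q$ of at most $n$ points, of the number of sets $Q\cap h$
of size at most $k$, where $h\in H$.

\smallskip\noindent
(II) Let $V$ be any finite-dimensional space of real functions on a nonempty
set $Z$. Consider the maximum, over sets $Q\subseteq V$ of at most $n$
functions, of the number of sets $\{f\in Q\mid f(z)<w\}$ of size at most $k$,
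where $z\in Z$ and $w\in\R$.
\end{corollary}

\begin{proof}
For (I), take $X=H$, and write each halfspace as
$h=\{p\mid\langle v_h,p\rangle+c_h<0\}$. As $p$ varies over $\R^d$, the
functions $h\mapsto\langle v_h,p\rangle+c_h$ form an affine space. For (II),
take $X=Z\times\R$ and the affine space of the functions
$(z,w)\mapsto f(z)-w$.
\end{proof}

The bound extends to non-constant depth. We combine the sampling argument of
Clarkson and Shor \cite{CS89} with the idea, used by Buzaglo et al.\
\cite{BPR13}, of naming each cell by a small subset.

\begin{corollary}\label{cor:depth}
For a linear family of grid dimension $r$, there is a constant $\delta$ such
that $\varphi_k(n)=O\bigl((n/k)^{r+\eps}k^\delta\bigr)$, uniformly for
$2\le k\le n$.
\end{corollary}

\begin{proof}
The total number of cells is polynomial in the number of ranges. So the cells
of any $P$ form a set system of VC dimension at most some constant $\delta$.
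Down-shifting \cite{Fra83} gives an injection that maps each cell $T$ to a
subset $T'\subseteq T$ of size at most $\delta$. Sample every range of $P$
independently with probability $1/k$. If $|T|\le k$, then with probability at
least $k^{-\delta}(1-1/k)^k\ge k^{-\delta}/4$ the sample meets $T$ exactly in
$T'$. In this case $T'$ is a cell of the sample, of depth at most $\delta$. By
Theorem~\ref{thm:main} and the standard bound on binomial moments, the
expected number of such cells is $O((n/k)^{r+\eps})$.
\end{proof}

\begin{remark}\label{rem:43}
One cannot replace ``linear'' with ``semialgebraic'' in
Theorem~\ref{thm:main}. Let $X$ be the set of pairs $(p,\ell)$, where $p$ is a
point on a line $\ell$ in the plane. For each point, and for each line, take
the range of all the pairs in which it appears. Every cell has depth at most
two, and the cells of depth two are the incidences. So
$\varphi_k(n)=\Theta(n^{4/3})$ for $k\ge2$ \cite{ST83}, although there is no
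$2$-grid of side two.
\end{remark}

\section{Computing the exponent}

By Theorem~\ref{thm:main}, it remains to understand large grids. We begin with
halfspaces, and then show how to reduce other families to their slices.

\subsection{Halfspaces}

\begin{lemma}\label{lem:half}
The ranges $\{f<0\}$, where $f$ is an affine function on $\R^d$, have grid
dimension at most $\floor{d/2}$.
\end{lemma}

\begin{proof}
Consider an $r$-grid of side $K+1$, defined by functions $f_{i,l}$. After
adding a small positive constant to these functions, none of them vanishes at
a point of the grid. Let $Q$ be the polyhedron defined by $f_{i,l}\ge0$, for
$i\in[r]$ and $l\in[K]$. Fix $a\in[K]^r$, and consider the $2^r$ points
$x_{a'}$ with $a'_i\in\{a_i,K+1\}$ for all $i$. The map
$(f_{1,a_1},\dots,f_{r,a_r})$ sends one of them into each open orthant of
$\R^r$, so it vanishes at some convex combination of them. All the other
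constraints of $Q$ are strictly satisfied there. Thus $Q$ has at least $K^r$
faces. By the Upper Bound Theorem \cite{McM70} it has
$O\bigl((rK)^{\floor{d/2}}\bigr)$ faces, and the claim follows by letting $K$
grow.
\end{proof}

\subsection{Slicing the domain}

We use the following consequence of the lexicographic Ramsey theorem. (That
theorem is stated for injective functions; ties can be broken arbitrarily.)

\begin{fact}[Fishburn and Graham \cite{FG93}]\label{fact:lex}
For all $q$ and $R$ there is an $M$ with the following property. For every
function $g\colon[M]^q\to\R$, there are a box $B\subseteq[M]^q$ of side $R$, a
coordinate $i$, and a sign $\xi\in\{-1,1\}$, such that $g(a)\le g(a')$ for all
$a,a'\in B$ with $\xi a_i<\xi a'_i$.
\end{fact}

The next proof is a finite counterpart of the model-theoretic fact that one
real number can disturb only one row of an indiscernible array; compare
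\cite{KOU13}. A subset of $X$ \emph{contains} a grid if it contains its points.

\begin{theorem}\label{thm:slice}
Let $\F$ be a linear family in which $X$ and all the functions are
semialgebraic, and let $\pi\colon X\to\R^m$ be a semialgebraic map. Suppose
that, for some $r\ge0$ and $K_0$, no set $\pi^{-1}(t)$ contains an
$(r+1)$-grid of side $K_0$. Then $\F$ has grid dimension at most $r+m$, and so
$\varphi_k(n)=O(n^{r+m+\eps})$.
\end{theorem}

\begin{proof}
A \emph{$j$-slice} is a subset of $X$ obtained by fixing the values of
$\pi_1,\dots,\pi_j$. We claim that for all $j<m$, $q\ge1$ and $K$, there is an
$M$ such that if a $j$-slice contains a $(q+1)$-grid of side $M$, then some
$(j+1)$-slice contains a $q$-grid of side $K$. Applying the claim $m$ times to
a large $(r+m+1)$-grid would contradict the hypothesis, so it implies the
theorem.

Take a $j$-slice and $qK$ ranges, and prescribe which of these ranges should
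contain a point. The values of $\pi_{j+1}$ at the points of the slice that
obey the prescription form a subset of $\R$. These subsets form a
semialgebraic family, parametrized by the slice and by the coefficients of the
ranges. So each of them has at most $C$ connected components, for some
constant $C\ge1$. Let $R=CK^q+1$.

Apply Fact~\ref{fact:lex} to $g(a)=\pi_{j+1}(x_a)$. After reordering, we get a
$(q+1)$-grid of side $R$, and numbers $\tau_1\le\dots\le\tau_{R-1}$, with
\[
   g(a,l)\le\tau_l\le g(a,l+1)\qquad\text{for all $a\in[R]^q$ and $l<R$.}
\]
Keep only the first $K$ ranges in each of the first $q$ rows. For
$a\in[K]^q$, let $Z_a\subseteq\R$ be the set defined above, for the
prescription that exactly $u_{1,a_1},\dots,u_{q,a_q}$ contain the point. It
contains $g(a,l)$ for every $l$. If $\tau_l\notin Z_a$, then $g(a,l+1)$ lies
in a later component of $Z_a$ than $g(a,l)$. This happens for fewer than $C$
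values of $l$. Hence some $\tau_l$ belongs to all $K^q$ sets $Z_a$, and the
$(j+1)$-slice given by $\pi_{j+1}=\tau_l$ contains a $q$-grid of side $K$.
\end{proof}

\begin{remark}\label{rem:alpha}
The $\eps$ in Theorem~\ref{thm:main} cannot be removed. The regions
$\{(x,y)\mid a<x<a',\ y>cx+c'\}$ above segments form a linear family. On a
vertical line they are nested, so such a line contains no $1$-grid of side
two, and the grid dimension is at most one. However, the lower envelope of $n$
segments can have $\Omega(n\alpha(n))$ crossings \cite{WS88}, where $\alpha$
is the inverse Ackermann function. Just above each crossing there is a
different cell of depth two.
\end{remark}

\begin{corollary}\label{cor:mixed}
Consider the ranges $\{f<0\}$, where $f(t,y)$ is a polynomial of degree at
most $D$, for a constant $D\ge2$, in $t\in\R^m$ and $y\in\R^d$, and $f$ is
affine in $y$. Their grid dimension is $m+\floor{d/2}$.
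\end{corollary}

\begin{proof}
The upper bound follows from Lemma~\ref{lem:half} and
Theorem~\ref{thm:slice}, with $\pi(t,y)=t$. For the lower bound, use the rows
$(t_i-l)^2<1/4$, for $i\le m$, and $y_{2i}-2l\,y_{2i-1}+l^2<1/4$, for
$i\le d/2$. As points, use the integer points with $y_{2i}=y_{2i-1}^2$.
\end{proof}

\begin{remark}
For $d=1$ we recover the exponent of Sharir's bound \cite{Sha94} for
polynomials, with no charging scheme. The case $m=1$ describes $n$ points that
move generically in $\R^d$ along polynomial trajectories. When their convex
hull changes, $d+1$ of them lie on a supporting hyperplane. Each tuple does so
$O(1)$ times, and at such a time it is cut off by a non-vertical halfspace, so
it is a cell of depth $d+1$. Thus the hull changes
$O(n^{\floor{d/2}+1+\eps})$ times. By the lifting map, the Delaunay
triangulation changes $O(n^{\ceil{d/2}+1+\eps})$ times. For comparison, Albers
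et al.\ \cite{AGMR98} proved a bound slightly above $n^{d+1}$, and Rubin
\cite{Rub15} proved $O(n^{2+\eps})$ for points moving along lines in the plane
at unit speed.
\end{remark}

\section{Final Remarks}

Theorem~\ref{thm:main} concerns the worst case over a whole linear family. It
does not determine the exponent when the coefficients are tied by nonlinear
relations, as they are for congruent balls or cylinders.
Remark~\ref{rem:43} shows that some restriction is needed, and it would be
useful to know which of these families are roundable.

The constants in our bounds grow very quickly as $\eps$ decreases. We do not
know whether the factor $n^\eps$ can always be replaced with a
polylogarithmic one.

Finally, suppose that a linear family is semialgebraic over the rationals. The
absence of an $r$-grid of side $K$ is then a first-order statement about the
reals. So whenever the exponent is less than $r$, this can be verified
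mechanically, by running Tarski's decision procedure for $K=2,3,\dots$. We
have no such procedure for lower bounds.

\begin{problem}[Computing the grid dimension]
Is there an algorithm that computes the grid dimension of a semialgebraic
linear family from its description?
\end{problem}

\end{document}
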